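# Positive product formulas fail for special functions associated with root systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that the Bessel functions of a root system satisfy a positive product formula for all nonnegative multiplicities. It fails on an explicit open set of multiplicities for $B_n$ ($n\ge3$) and $F_4$. For the same multiplicities, positivity fails for Heckman–Opdam hypergeometric functions, for Jacobi polynomials, and for their linearization coefficients. We also show that a positive product formula for $BC_n$ Jacobi polynomials forces the short root multiplicity into a Wallach set, and that nonnegative linearization fails in every type other than $A$. Away from the walls, the Bessel product formula is always positive.

## 1. Introduction

Spherical functions are characterized by the product formula $\varphi(x)\varphi(y)=\int_K\varphi(xky)\,dk$. The theories of Heckman–Opdam and Dunkl extend spherical functions to arbitrary root multiplicities $k\ge0$. Oblomkov [Ob] realized a discrete three-parameter family of the $BC_n$ polynomials through vector-valued spherical functions. A basic question is whether the product formula survives for general $k$ as an average over a probability measure.

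Let $R$ be a root system spanning a Euclidean space $\mathfrak a$, with reflection group $W$, closed chamber $C$ and multiplicity $k\ge0$. Let $J(x,s)$ be its Bessel function. If $R$ is not reduced, $J$ is formed with the multiplicities $k_\alpha+k_{2\alpha}$. For crystallographic $R$, let $F_\lambda$ be the hypergeometric function [HS]. For a dominant weight $\lambda$, let $\varphi_\lambda(x)=F_{\lambda+\rho}(ix)$ be the Jacobi polynomial, so that $\varphi_\lambda(0)=1$.

We consider four properties. In the first three, $\mu$ must be a probability measure depending only on $x$ and $y$.

- **(Bes)** For all $x,y$: $\ J(x,s)J(y,s)=\int_C J(z,s)\,d\mu(z)$ for $s\in i\mathfrak a$.
- **(Hyp)** For all $x,y$: $\ F_\lambda(x)F_\lambda(y)=\int_C F_\lambda\,d\mu$ for $\lambda\in i\mathfrak a$.
- **(Pol)** For all $x,y$: $\ \varphi_\lambda(x)\varphi_\lambda(y)=\int\varphi_\lambda\,d\mu$ for all dominant weights $\lambda$.
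- **(Lin)** Every product $\varphi_\lambda\varphi_{\lambda'}$ is a nonnegative combination of Jacobi polynomials.

Each is necessary for the existence of a hypergroup with these functions as characters.

### Known results

It is a long-standing conjecture that (Bes) holds for all $k\ge0$; see Rösler [R2] and Rösler–Voit [RV1]. Its type $B$ case is recorded as open in [X], published in 2026. The trigonometric problem is discussed in [R4, RR]. In type $A$, (Lin) is a weak form of Stanley's conjecture [St].

Positivity is classical for symmetric spaces and in rank one [G, FK]. Beyond this, the main results are as follows.

- Rösler proved a radial version of (Bes) for all $k\ge0$ [R2].
- Interpolation of Grassmannians gives (Bes), (Hyp) and (Pol) on three half-lines of multiplicities of type $B$ or $BC$ [R3, R4, RR]. Voit [V] extended one of these families.
- Biane, Bougerol and O'Connell proved (Bes) for $k=1$ and every finite reflection group [BBO].
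- A single function $J$ or $F_\lambda$ is the Laplace transform of a positive measure [R1, MS].

The negative results I know concern different questions: nonsymmetric Dunkl translation, and Sonine formulas between two different multiplicities [RV2].

### New results

Write $(a)_j=a(a+1)\cdots(a+j-1)$, and put
$$Q(\varepsilon,\theta)=(2\theta-\varepsilon+\tfrac12)_3-(2\theta+1)(\theta+\varepsilon+\tfrac12)_3,$$
$$\Omega=\{(\varepsilon,\theta):0<\varepsilon<\theta,\ Q(\varepsilon,\theta)>0\}.$$

**Theorem 1.** *The open set $\Omega$ contains every $(\varepsilon,\theta)$ with*
$$0<\theta<1,\qquad 0<\varepsilon\le\theta(1-\theta)/20 .$$
*Suppose that $W$ has a parabolic subgroup of type $B_3$, with total multiplicity $\varepsilon$ on its mirrors $x_i=0$ and $\theta$ on its mirrors $x_i=\pm x_j$. If $(\varepsilon,\theta)\in\Omega$, then (Bes), (Hyp), (Pol) and (Lin) all fail.*

This covers $B_n$, $C_n$, $BC_n$ for $n\ge3$, and $F_4$. Thus the conjecture is false for every irreducible reflection group of rank at least three with two classes of reflections. For $B_3$, (Bes) fails at $x=y=(1,1,1)$.

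The $\beta$-addition of $n\times p$ matrices [X] is defined by multiplying $B_n$ Bessel functions with $\theta=\beta/2$ and $\varepsilon=\theta(p-n+1)-\frac12$.

**Corollary.** *For all integers $p\ge n\ge3$, there is an interval of $\beta$ on which $\beta$-addition of $n\times p$ matrices does not always produce a probability measure. For square matrices this happens whenever $1<\beta\le1.05$.*

For polynomials there are further obstructions, which persist for large multiplicities. On $BC_n$, let $k_1,k_2,k_3$ be the multiplicities of $e_i$, $e_i\pm e_j$, $2e_i$.

**Theorem 2.** *Let $R=BC_n$, $n\ge2$ and $k_2>0$. If (Pol) holds, then*
$$k_1\in\{0,k_2,\dots,(n-1)k_2\}\cup\big((n-1)k_2,\infty\big).$$
*If $k_2\in\{\frac12,1,2\}$ and $k_3=k_2-\frac12$, this condition is also sufficient.*

For example, (Pol) fails for $n=2$ and $k=(1,2,\frac12)$. These are the polynomials that [Ob] constructs on $GL(5)$ with $\vec\kappa=(0,1,0)$.

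**Theorem 3.** *Let $R$ be crystallographic, reduced, irreducible and not of type $A$. Then (Lin) fails for every constant multiplicity $k>3$. If $R$ has two root lengths, it fails for every $k>1$.*

Finally, the failure of (Bes) is caused by the walls.

**Theorem 4.** *For every $R$ and every $k\ge0$, the formula in (Bes) holds with a probability measure whenever $y+\operatorname{conv}(Wx)\subset C$.*

I do not determine the full set of multiplicities satisfying (Bes). In particular, (Bes) for constant multiplicities, including type $A$, remains open.

To prove Theorem 1 we magnify the hypothetical measure twice. Magnifying it at the top vertex of its support gives a positive measure with an elementary Laplace transform (§§2–3). Magnifying again along an axis gives a functional on the $A_2$ plane. This functional takes a negative value on the discriminant times a Gaussian (§4).

## 2. Asymptotics along a wall

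In §§2–4 and §8 we take $R$ reduced. The Dunkl operators are
$$T_\xi f(x)=\partial_\xi f(x)+\sum_{\alpha\in R_+}k_\alpha\langle\alpha,\xi\rangle\frac{f(x)-f(\sigma_\alpha x)}{\langle\alpha,x\rangle}.$$
The Dunkl kernel $E(x,s)$ is entire and symmetric in its arguments. It satisfies
$$T_\xi E(\cdot,s)=\langle\xi,s\rangle E(\cdot,s),\qquad E(0,s)=1,$$
as well as $E(wx,ws)=E(x,s)$ and $E(tx,s)=E(x,ts)$; see [RV1]. By definition, $J(x,s)=|W|^{-1}\sum_wE(x,ws)$.

By Rösler's theorem [R1], for real $x$ the function $E(x,\cdot)$ is the Laplace transform of a probability measure on $\operatorname{conv}(Wx)$. Hence $E>0$ on $\mathfrak a\times\mathfrak a$, and
$$J(x,s)=\int e^{\langle\eta,s\rangle}\,dm_x(\eta)\tag{1}$$
for a probability measure $m_x$ on $\operatorname{conv}(Wx)$.

Fix $\omega\in C$. Let $L=R\cap\omega^\perp$, with reflection group $W_L$ and with kernels $E^L,J^L$ on $\mathfrak a$. Put
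$$N=R_+\setminus L,\qquad U=\{s:\langle\alpha,s\rangle>0\ \text{for all }\alpha\in N\},\qquad D(s)=\prod_{\alpha\in N}\langle\alpha,s\rangle^{k_\alpha}.$$
All three are $W_L$-invariant.

**Lemma 5.** *There is a constant $c>0$ such that, locally uniformly in $(z,s)\in\mathfrak a\times U$,*
$$\lim_{t\to\infty}D(t\omega)\,e^{-t\langle\omega,s\rangle}J(t\omega+z,s)=c\,D(s)^{-1}J^L(z,s).$$

We use the differential equation along a ray, as Rösler and de Jeu [RdJ] did for regular directions.

*Proof.* For large $t$, set
$$v_w(t;z,s)=D(t\omega+z)\,e^{-t\langle\omega,s\rangle}E(t\omega+z,ws)>0.$$
The equation for $T_\omega$ gives
$$v_w'=-\langle\omega,s-ws\rangle v_w+\sum_{\alpha\in N}\frac{k_\alpha\langle\alpha,\omega\rangle}{\langle\alpha,t\omega+z\rangle}\,v_{\sigma_\alpha w}.$$
The number $\langle\omega,s-ws\rangle$ is zero for $w\in W_L$ and positive otherwise. To see this, use $W_L$ to move $s$ into $C$. Its stabilizer then lies in $W_L$, and $\langle\omega,ws\rangle$ is maximal exactly on the product of the stabilizers of $\omega$ and $s$.

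Let $A=\sum_{w\in W_L}v_w$ and $B=\sum_{w\notin W_L}v_w$. Since $\sigma_\alpha\notin W_L$ for $\alpha\in N$, there are locally uniform constants $b,g>0$ with
$$0\le A'\le bB/t,\qquad B'\le-gB+b(A+B)/t .$$
The ratio $q=B/A$ satisfies $q'\le-gq+b(1+q)/t$, so $q=O(1/t)$. Then $A'/A=O(t^{-2})$. Thus $A$ is bounded, $B=O(1/t)$, and $0\le v_1'=O(t^{-2})$. It follows that $v_1$ converges locally uniformly to a continuous function $v(z,s)>0$.

Next apply the equation for $T_z$ at $t\omega+rz$ and let $t\to\infty$. The terms from $N$ disappear, and for $r>0$ we get
$$\frac d{dr}v(rz,s)=\langle z,s\rangle v(rz,s)-\frac1r\sum_{\alpha\in L_+}k_\alpha\big(v(rz,s)-v(r\sigma_\alpha z,s)\big).$$
The kernel $E^L$ satisfies the same equation. Let $u=v(\cdot,s)-v(0,s)E^L(\cdot,s)$ and $n(r)=\sum_{w\in W_L}u(rwz)^2$. The reflection terms contribute nonpositively to $n'$, so $n'\le2|z||s|\,n$. Since $n(0+)=0$, we obtain $v(z,s)=v(0,s)E^L(z,s)$.

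Finally, $E(t\omega,\cdot)$ is $W_L$-invariant. The Dunkl equation in $s$ therefore gives, at $z=0$,
$$\partial_\xi\big(D(s)v_1\big)=D(s)\sum_{\alpha\in N}\frac{k_\alpha\langle\alpha,\xi\rangle}{\langle\alpha,s\rangle}\,v_{\sigma_\alpha}\longrightarrow0 .$$
So $D(s)v(0,s)$ is constant on the convex set $U$. For $w\in W_L$ we have $v_w(t;z,s)=v_1(t;z,ws)$. Sum over $w$ and use $D(t\omega+z)/D(t\omega)\to1$. ∎

## 3. The measure near its top vertex

Let $K$ be the closed convex cone generated by $R_+$. It is the dual cone of $C$.

**Lemma 6.** *Suppose that $\mu$ satisfies the formula in (Bes) for some $x,y\in C$. Then the formula also holds for real $s$. Moreover, every $z\in\operatorname{supp}\mu$ satisfies $x+y-z\in K$ and $|z|\le|x+y|$.*

*Proof.* By (1) and uniqueness of Fourier transforms, $m_x*m_y=\int m_z\,d\mu(z)$. Tonelli's theorem gives the formula for real $s$.

For $s$ in the interior of $C$, it follows that
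$$\int e^{-t\langle x+y,s\rangle}J(z,ts)\,d\mu(z)\le1 .$$
Lemma 5 with $\omega=z$ gives $t^{-1}\log J(z,ts)\to\langle z,s\rangle$. By Fatou's lemma, $\langle z,s\rangle\le\langle x+y,s\rangle$ on the support of $\mu$. This extends to all $s\in C$ by continuity. Taking $s=z$ gives the norm bound. ∎

By weak compactness, the set of pairs $(x,y)$ that admit a measure $\mu$ is therefore closed. In particular, failure at one pair implies failure on an open set of regular pairs.

**Proposition 7.** *If the formula in (Bes) holds for $x=y=\omega$, then there is a positive measure $\nu$ on $K$ such that*
$$D(s)^{-1}=\int_KJ^L(-z,s)\,d\nu(z)\qquad(s\in U+i\mathfrak a).\tag{2}$$

*Proof.* By scaling, $J(t\omega,s)^2=\int J(tz,s)\,d\mu(z)$. Let $\nu_t$ be the image of $\mu$ under $z\mapsto t(2\omega-z)$, multiplied by $D(t\omega)^2/(cD(2t\omega))$. Put
$$\Phi_t(z,s)=c^{-1}D(2t\omega)\,e^{-2t\langle\omega,s\rangle}J(2t\omega-z,s).$$
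For $s\in U$, Lemma 5 gives
$$\Phi_t(z,s)\to D(s)^{-1}J^L(-z,s)>0,\qquad \int\Phi_t(z,s)\,d\nu_t(z)\to D(s)^{-2}.\tag{3}$$
The first limit is locally uniform in $z$. Hence the measures $\nu_t$ are locally bounded, and a subsequence converges vaguely to a positive measure $\nu$.

We must control the tails. By Lemma 6, every $\nu_t$ is supported in the closed cone
$$K'=\{z\in K:\langle\alpha,z\rangle\le0\ \text{for all }\alpha\in L_+\}.$$
If $z\in K'$ and $\langle\omega,z\rangle=0$, then $z$ is a nonnegative combination of roots in $L_+$, so $|z|^2\le0$. Thus the sets $\{z\in K':\langle\omega,z\rangle\le M\}$ are compact.

Choose $\delta>0$ with $s-\delta\omega\in U$. For $x\in C$, formula (1) gives $J(x,s)\le e^{\delta\langle\omega,x\rangle}J(x,s-\delta\omega)$. On the support of $\nu_t$, therefore,
$$\Phi_t(z,s)\le e^{-\delta\langle\omega,z\rangle}\,\Phi_t(z,s-\delta\omega).$$
So the region $\langle\omega,z\rangle>M$ contributes $O(e^{-\delta M})$ to the integral in (3), uniformly for large $t$.

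We may now pass to the limit, which gives (2) on $U$. Since $|J^L(-z,s)|\le J^L(-z,\operatorname{Re}s)$, both sides are holomorphic on $U+i\mathfrak a$, and the identity extends. ∎

## 4. Failure of (Bes)

Let $0<\varepsilon<\theta$, and let $S\subset R$ be the parabolic subsystem in Theorem 1. We may assume that $S$ is spanned by simple roots. In orthonormal coordinates on its span, its positive roots are positive multiples of $e_i$ and $e_i\pm e_j$ ($i<j\le3$).

Choose $\omega\in C$ so that $L$ is the $A_2$ system of roots proportional to the $e_i-e_j$. Assume that the formula in (Bes) holds at $x=y=\omega$. We prove that $Q(\varepsilon,\theta)\le0$.

Let
$$V=\operatorname{span}L=\{\tau\in\mathbb R^3:\tau_1+\tau_2+\tau_3=0\},\qquad w_\theta(\tau)=\prod_{i<j}|\tau_i-\tau_j|^{2\theta}.$$
The Dunkl transform of an $S_3$-invariant Schwartz function on $V$ is
$$\mathcal Fh(z)=c_\theta\int_Vh(\tau)J^L(z,-i\tau)\,w_\theta(\tau)\,d\tau,$$
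where $c_\theta>0$ is chosen so that $e^{-|z|^2/2}$ is fixed.

### Step 1. An explicit positive functional

Define
$$g(x)=(1+ix)^{-\varepsilon}(2-ix)^{-\theta},\qquad \ell(x)=\frac{\varepsilon}{1+ix}+\frac{2\theta}{2-ix},$$
$$G(\tau)=g(\tau_1)g(\tau_2)g(\tau_3)\big(\ell(\tau_1)+\ell(\tau_2)+\ell(\tau_3)\big).$$
We claim that, for invariant Schwartz functions $h$,
$$\mathcal Fh\ge0\quad\Longrightarrow\quad\int_Vh\,G\,w_\theta\,d\tau\ge0.\tag{4}$$

Let $\omega'\in C$ be orthogonal to every simple root except the one proportional to $e_3$, and normalize it by $\langle\omega',e_3\rangle=1$. Then $\langle\omega',e_i\rangle=1$ for $i=1,2,3$. Choose $\omega''\in C$ with $R\cap(\omega'')^\perp=S$. For $M>0$, the vector $s_M=\omega'+M\omega''$ lies in $U$ and is orthogonal to $V$.

Differentiating (2) in the direction $\omega'$ gives, for $\tau\in V$,
$$-\partial_{\omega'}(D^{-1})(s_M+i\tau)=\int_KJ^L(z_V,-i\tau)\,\langle z,\omega'\rangle\, e^{-\langle z,s_M\rangle}\,d\nu(z),$$
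where $z_V$ is the projection of $z$ to $V$. Since $\langle z,\omega'\rangle\ge0$ on $K$, this is the transform of a finite positive measure. By Fubini's theorem, (4) holds with this function in place of $G$.

Factor $D=D_SD'$, where $D_S$ is the product over $S_+\setminus L$ and $D'$ is the product over $R_+\setminus S$. As $M\to\infty$, the ratio $D'(s_M)/D'(s_M+i\tau)$ has modulus at most $1$ and tends to $1$. Also $\partial_{\omega'}\log D'(s_M+i\tau)=O(1/M)$, uniformly in $\tau$. Up to a positive constant,
$$D_S(s)^{-1}=\prod_is_i^{-\varepsilon}\prod_{i<j}(s_i+s_j)^{-\theta}.$$
At $s=s_M+i\tau$ we have $s_j=1+i\tau_j$, and the sum of the other two coordinates is $2-i\tau_j$. Hence $-D'(s_M)\,\partial_{\omega'}(D^{-1})(s_M+i\tau)$ converges boundedly to a positive multiple of $G(\tau)$. This proves (4).

### Step 2. Concentration on the root lines

Suppose that $\mathcal Fh\ge0$. Every dilate of $h$ has the same property, so
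$$\int_Vh(u)\,G(tu)\,w_\theta(u)\,du\ge0\qquad(t>0).$$
By $S_3$-invariance we may restrict the integral to the region $|u_3|\le\min(|u_1|,|u_2|)$. There $|u_1|$ and $|u_2|$ are comparable to $|u|$. With $\kappa=\varepsilon+\theta$, this gives
$$t^{2\kappa}|G(tu)|\,w_\theta(u)\le \text{const}\cdot(1+t|u_3|)^{-1-\kappa}|u|^{4\theta-2\varepsilon}.$$

Substitute
$$u=\Big(T-\frac{\sigma}{2t},\,-T-\frac{\sigma}{2t},\,\frac\sigma t\Big)$$
and multiply the integral by $t^{1+2\kappa}$. The Jacobian is a constant times $1/t$. Since $4\theta>2\varepsilon$ and $h$ is Schwartz, the new integrand is dominated by a multiple of $(1+|\sigma|)^{-1-\kappa}(1+T^2)^{-1}$.

As $x\to\pm\infty$, we have $g(x)\sim|x|^{-\kappa}e^{\pm i\pi(\theta-\varepsilon)/2}$. The phases of $g(tu_1)$ and $g(tu_2)$ cancel, so for $T\ne0$,
$$t^{2\kappa}G(tu)\to|T|^{-2\kappa}g(\sigma)\ell(\sigma).$$
Dominated convergence yields
$$\int_{\mathbb R}g(\sigma)\ell(\sigma)\,d\sigma\cdot\int_{\mathbb R}h(T,-T,0)\,|T|^{4\theta-2\varepsilon}\,dT\ge0 .$$

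Cauchy's beta integral states that
$$\int_{\mathbb R}\frac{d\sigma}{(1+i\sigma)^a(2-i\sigma)^b}=\frac{2\pi\,3^{1-a-b}\,\Gamma(a+b-1)}{\Gamma(a)\Gamma(b)}\qquad(a+b>1).$$
So the first factor equals $2\pi\,3^{1-\kappa}\Gamma(\kappa)/(\Gamma(\varepsilon)\Gamma(\theta))$. It is positive because $\varepsilon>0$. (It vanishes at $\varepsilon=0$, consistently with (Bes) for real square matrices, where $(\varepsilon,\theta)=(0,\frac12)$.) We conclude that
$$\mathcal Fh\ge0\quad\Longrightarrow\quad\int_0^\infty h(T,-T,0)\,T^{4\theta-2\varepsilon}\,dT\ge0.\tag{5}$$

### Step 3. The test function

Use polar coordinates $(r,\psi)$ on $V$, with the mirrors at $\sin3\psi=0$. The root lines are then $\cos3\psi=0$. On invariant functions the Dunkl Laplacian is
$$\partial_r^2+\frac{1+6\theta}r\,\partial_r+\frac1{r^2}\big(\partial_\psi^2+6\theta\cot(3\psi)\,\partial_\psi\big).$$
It annihilates the invariant polynomial
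$$H=r^6\,\frac{2(\theta+1)\cos^23\psi-1}{2\theta+1}.$$
Take
$$f=(r^6-H)e^{-r^2/2}=\frac{2\theta+2}{2\theta+1}\,r^6\sin^2(3\psi)\,e^{-r^2/2}\ge0,\qquad h=\mathcal Ff .$$
Since $f$ is even, Fourier inversion gives $\mathcal Fh=f\ge0$.

The Hecke identity [DX] says that $\mathcal F$ multiplies $Pe^{-r^2/2}$ by $(-i)^m$ when $P$ is Dunkl-harmonic and homogeneous of degree $m$. By scaling, $\mathcal F(e^{-ar^2/2})=a^{-1-3\theta}e^{-r^2/(2a)}$. Therefore, on a root line,
$$h=(-2\partial_a)^3\Big[a^{-1-3\theta}e^{-r^2/(2a)}\Big]_{a=1}-\frac{r^6e^{-r^2/2}}{2\theta+1}.$$

Put $p=2\theta-\varepsilon+\frac12$. Since $\int_0^\infty e^{-r^2/(2a)}r^{2p-1}dr=2^{p-1}\Gamma(p)a^p$, integration along the root line gives
$$\int_0^\infty h\,r^{2p-1}dr=2^{p+2}\Gamma(p)\Big[(1+3\theta-p)_3-\frac{(p)_3}{2\theta+1}\Big]=-\frac{2^{p+2}\Gamma(p)}{2\theta+1}\,Q(\varepsilon,\theta).$$
By (5), $Q(\varepsilon,\theta)\le0$. Hence (Bes) fails on $\Omega$.

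### Step 4. The parameter range and the Corollary

Expanding the products gives
$$Q(0,\theta)=2\theta(1-\theta)(1+\theta)^2 .$$
For $0<\theta<1$ and $0\le\varepsilon\le\frac1{80}$,
$$|\partial_\varepsilon Q|\le3(2\theta+\tfrac32)^2+9(\theta+\varepsilon+\tfrac32)^2<36(1+\theta)^2 .$$
Thus $Q>0$ when $0<\varepsilon\le\theta(1-\theta)/20$.

For $n\times p$ matrices, let $\beta$ decrease to $1/(p-n+1)$. Then $\varepsilon\downarrow0$, while $\theta$ tends to a point of $(0,1)$, so $(\varepsilon,\theta)$ eventually lies in $\Omega$. For square matrices, $\varepsilon=(\beta-1)/2$ and
$$Q(\varepsilon,\tfrac12+\varepsilon)=\tfrac98-\tfrac{153}4\varepsilon-\tfrac{169}2\varepsilon^2-63\varepsilon^3-16\varepsilon^4 .$$
This is positive for $0<\varepsilon\le\frac1{40}$, which proves the Corollary.

## 5. The trigonometric settings

The following proposition completes the proof of Theorem 1.

**Proposition 8.** *Each of (Hyp), (Pol) and (Lin) implies (Bes).*

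*Proof.* We use three known facts.

**(a) Rational limit** [dJ, BØ]. As $\delta\to0$, $F_{\lambda/\delta}(\delta x)\to J(x,\lambda)$, locally uniformly in complex $x$ and $\lambda$. In particular, if $\lambda_\delta$ are dominant weights with $\delta\lambda_\delta\to\lambda$, then $\varphi_{\lambda_\delta}(\delta x)\to J(x,i\lambda)$.

**(b) Positive coefficients** ([M, §11]; see [RR, §2]). The polynomial $\varphi_\lambda$ is a convex combination of characters $e^{i\langle\eta,\cdot\rangle}$, and $\eta=\lambda$ has positive weight.

**(c) Paley–Wiener theory** [Op]. For real $x$, $|F_\lambda(x)|\le|W|^{1/2}\exp\max_w\langle wx,\operatorname{Re}\lambda\rangle$. The hypergeometric transform identifies invariant smooth functions supported in $\operatorname{conv}(Wx)$ with invariant Paley–Wiener functions of the corresponding type. Its inverse is $f=\int_{i\mathfrak a}\hat f(\lambda)F_\lambda\,d\pi(\lambda)$, where $\pi$ is the Plancherel measure.

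*Assume (Hyp).* We first show that $\mu$ is supported in $Z=\operatorname{conv}W(x+y)$ when $x,y\in C$. Let $f$ be an invariant test function vanishing near $Z$. By inversion,
$$\int f\,d\mu=\int\hat f(\lambda)F_\lambda(x)F_\lambda(y)\,d\pi(\lambda).$$
Let $\chi$ be an invariant Paley–Wiener function with $\chi(0)=1$. By (c), for small $\eta>0$ the function $\chi(\eta\lambda)F_\lambda(x)F_\lambda(y)$ is the integral of $F_\lambda$ against a density supported close to $Z$. Inserting $\chi(\eta\lambda)$ in the last integral gives the integral of $f$ against that density, which is zero. Letting $\eta\to0$ gives $\int f\,d\mu=0$.

Now take the measures for $(\delta x,\delta y)$ and dilate them by $1/\delta$. They are all supported in $Z$. By (a), any weak limit point satisfies the formula in (Bes).

*Assume (Pol).* Let $\Lambda$ be the period lattice of the polynomials. Put $q=\sum_\varpi(1-\operatorname{Re}\varphi_\varpi)$, summed over the fundamental weights. By (b), $q(z)\ge c_1\operatorname{dist}(z,\Lambda)^2$ for some $c_1>0$. The measure $\mu_\delta$ for $(\delta x,\delta y)$ satisfies
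$$\int q\,d\mu_\delta=\sum_\varpi\Big(1-\operatorname{Re}\big[\varphi_\varpi(\delta x)\varphi_\varpi(\delta y)\big]\Big)=O(\delta^2).$$
Lift $\mu_\delta$ to the Voronoi cell of $\Lambda$ at $0$ and dilate by $1/\delta$. The resulting measures have bounded second moments, so they are tight. By (a) and $|\varphi_\lambda|\le1$, any limit point, folded into $C$, satisfies the formula in (Bes).

*Assume (Lin).* Choose dominant weights with $\delta\lambda_\delta\to x$ and $\delta\lambda'_\delta\to y$, and write $\varphi_{\lambda_\delta}\varphi_{\lambda'_\delta}=\sum_\eta c_\eta\varphi_\eta$. The $c_\eta$ are nonnegative, sum to $1$, and vanish unless $|\eta|\le|\lambda_\delta+\lambda'_\delta|$. Put mass $c_\eta$ at $\delta\eta$, evaluate the identity at $\delta\xi$, and take a weak limit. By (a) we obtain the formula in (Bes) at $s=i\xi$. ∎

## 6. Proof of Theorem 2

Put $\theta=k_2$, $a=k_1+k_3+\frac12$, $b=k_3+\frac12$ and $u_i=\sin^2(x_i/2)\in[0,1]$. The Jacobi polynomials are symmetric polynomials in $u$, and they are eigenfunctions of
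$$\mathcal D=\sum_i\Big(u_i(1-u_i)\partial_i^2+(a-(a+b)u_i)\partial_i\Big)+2\theta\sum_{i\ne l}\frac{u_i(1-u_i)}{u_i-u_l}\,\partial_i .$$
Let $\bar e_j$ be the $j$th elementary symmetric polynomial in $u$, divided by $\binom nj$. Set $A=1-n-a/\theta$ and $B=1-n-b/\theta$. Pairing the terms $(i,l)$ and $(l,i)$ gives
$$-\theta^{-1}\mathcal D\bar e_j=j(A+j-1)\,\bar e_{j-1}-j(A+B+j-1)\,\bar e_j .$$
The diagonal entries are distinct for $0\le j\le n$. By triangularity, $\varphi_{(1^j)}$ lies in the span of $\bar e_0,\dots,\bar e_j$. Hence
$$\varphi_{(1^j)}=\sum_{i=0}^j\frac{(-j)_i\,(j+A+B-1)_i}{(A)_i\,i!}\,\bar e_i\qquad(0\le j\le n),$$
with nonzero leading coefficient. By the Chu–Vandermonde identity, its value at $u=(1,\dots,1)$ is $(-1)^j(B)_j/(A)_j$.

Apply (Pol) with both $x$ and $y$ at this point. The resulting triangular system determines the moments $\int\bar e_i\,d\mu$. The Pfaff–Saalschütz identity
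$$\sum_{i=0}^j\frac{(-j)_i\,(j+A+B-1)_i}{(A)_i\,i!}\cdot\frac{(A-B)_i}{(A)_i}=\frac{(B)_j^2}{(A)_j^2}$$
exhibits its solution:
$$\int\bar e_j\,d\mu=\frac{(A-B)_j}{(A)_j}=\prod_{i=0}^{j-1}\frac{k_1-i\theta}{a+(n-1-i)\theta}.$$
If $(j-2)\theta<k_1<(j-1)\theta$ for some $2\le j\le n$, this is negative, although $\bar e_j\ge0$. This proves necessity.

Sufficiency follows from known results. For the three stated families, write $k_1=(p-n)\theta$. For integers $p\ge n$, the polynomials are the spherical functions of the Grassmannian of $n$-planes in $\mathbb F^{p+n}$, with $\mathbb F=\mathbb R,\mathbb C,\mathbb H$ [JC, RR]. For real $p>2n-1$, (Pol) is the product formula of Remling and Rösler [RR, §4]. ∎

The Wallach set also governs the Sonine formulas studied in [RV2].

## 7. Proof of Theorem 3

First, (Lin) passes to a standard parabolic subsystem $R'$. In the monic Jacobi polynomial of weight $\lambda$, keep only the exponents in $\lambda+\mathbb ZR'$. Their coefficients obey the eigenvalue recursion for $R'$, because $\rho-\rho'$ is orthogonal to $R'$. So they form the Jacobi polynomial of $R'$, times an exponential in the orthogonal directions. Applying this truncation to a product shows that every linearization coefficient of the monic polynomials of $R'$ is also one of $R$. It therefore suffices to treat $B_2$, $G_2$ and $D_4$.

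Let $k>1$, let $\vartheta$ be the short dominant root, and let $O=W\vartheta$. The quasi-minuscule Pieri formula [vDE] states that
$$\Big(\sum_{\eta\in O}e^{i\langle\eta,\cdot\rangle}-|O|\Big)\varphi_\lambda=\sum_{\eta\in O}V_\eta(\lambda+\rho)\,(\varphi_{\lambda+\eta}-\varphi_\lambda),$$
$$V_\eta(\xi)=\Big(1+\frac k{1+\langle\xi,\eta^\vee\rangle}\Big)\prod_{\alpha\in R:\ \langle\eta,\alpha^\vee\rangle>0}\Big(1+\frac k{\langle\xi,\alpha^\vee\rangle}\Big).$$
Terms with $\lambda+\eta$ not dominant vanish.

Put $Y(\lambda)=\sum_{\eta\in O}V_\eta(\lambda+\rho)$. Taking $\lambda=0$ shows that the factor in parentheses on the left is $Y(0)(\varphi_\vartheta-1)$. Hence the coefficient of $\varphi_\lambda$ in $\varphi_\vartheta\varphi_\lambda$ is $1-Y(\lambda)/Y(0)$.

The eigenvalue equation shows that the monic polynomial of weight $\vartheta$ has constant term $k|O|/(1+\langle\rho,\vartheta^\vee\rangle)$. With $h$ the Coxeter number, this gives
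$$Y(0)=|O|+\frac{k|O|}{1+k(h-1)} .$$

Let $I$ be a set of $m$ pairwise orthogonal short simple roots. Choose a dominant weight $\varpi$ orthogonal to exactly these simple roots, and let $\lambda=t\varpi$ with $t\to\infty$ through integers. The limits of $V_\eta(\lambda+\rho)$ are:

- $2(1+2k)/(1+k)$ for $\eta\in I$;
- $0$ for $\eta\in-I$;
- $\prod_{\alpha\in I}(1+\langle\eta,\alpha^\vee\rangle)$ for all other $\eta\in O$.

The last expression has average $1$ on each $W_I$-orbit. Therefore
$$Y(t\varpi)\to|O|+\frac{2mk}{1+k}.$$
A negative coefficient occurs whenever $2m(1+k(h-1))>|O|(1+k)$. For $B_2$, $G_2$ and $D_4$, take $(m,h,|O|)=(1,4,4)$, $(1,6,6)$ and $(3,6,24)$. The condition becomes $k>1$, $k>1$ and $k>3$, respectively. ∎

## 8. Proof of Theorem 4

By the closedness noted after Lemma 6, we may assume that $y+\operatorname{conv}(Wx)$ lies in the interior of $C$. This means that
$$\langle\alpha,y\rangle>M_\alpha:=\max_w|\langle\alpha,wx\rangle|\qquad(\alpha\in R_+).$$

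Fix $s$ and put
$$\Psi(x,y)=|W|^{-1}\sum_wE(x,ws)E(y,ws).$$
This function is invariant under the diagonal action of $W$. It satisfies $T^x_\xi\Psi=T^y_\xi\Psi$ and $\Psi(0,y)=J(y,s)$.

For $\xi\in Wx$, let $u(t,\xi,z)=\Psi(t\xi,z)$. The equation $T^x_\xi\Psi=T^y_\xi\Psi$ becomes
$$-\partial_tu+\langle\xi,\nabla_z\rangle u+\sum_{\alpha\in R_+}q_\alpha\big(u(t,\sigma_\alpha\xi,z)-u(t,\xi,z)\big)=0,\tag{6}$$
where
$$q_\alpha=k_\alpha\Big(\frac1t-\frac{\langle\alpha,\xi\rangle}{\langle\alpha,z\rangle}\Big).$$

Run a Markov process from $(t,\xi,z)=(1,x,y)$ as follows. The variable $t$ decreases at unit speed, $z$ moves with velocity $\xi$, and $\xi$ jumps to $\sigma_\alpha\xi$ at rate $q_\alpha$. Along every path, $z\in y+(1-t)\operatorname{conv}(Wx)$. Thus
$$\langle\alpha,z\rangle\ge\langle\alpha,y\rangle-(1-t)M_\alpha>tM_\alpha\ge t|\langle\alpha,\xi\rangle| .$$
So $0\le q_\alpha\le2k_\alpha/t$, and the process is well defined for all $t>0$. It does not depend on $s$.

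By (6), $u$ is a bounded martingale along the process. As $t\to0$, the position $z$ converges to a random point $Z\in C$, and we obtain $\Psi(x,y)=\mathbb E\,J(Z,s)$. Finally, average over the starting vectors $wx$, using
$$|W|^{-1}\sum_w\Psi(wx,y)=J(x,s)J(y,s).\qquad∎$$

As $y$ moves away from all walls, the rates tend to $k_\alpha/t$. Up to a time change, this limit is the reflection chain used in [JJLW] to represent the Dunkl kernel.
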